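\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Normal Cycles of Curvature Varifolds and Area Bounds at the Critical Exponent}
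\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if an integral $m$-varifold has second fundamental form $A\in L^m$ in the sense of Hutchinson, then the graph of its Gauss map is a current without boundary. Every such varifold therefore carries a Legendrian normal cycle. The dimension, codimension and multiplicity are arbitrary, and the exponent $m$ cannot be lowered.

We deduce that area ratios are controlled linearly by $\int|A|^m$, that the density exists and is an integer at every point, and that every tangent varifold is a sum of planes. We also obtain the Chern--Gauss--Bonnet theorem for these varifolds, and the weak continuity of their curvature measures up to integer point masses.
\end{abstract}

\section{Introduction}

There are two established ways of giving a second fundamental form to a non-smooth submanifold. Hutchinson \cite{Hut86a} asks that the tangent plane be weakly differentiable along a varifold. The resulting \emph{curvature varifolds} have good compactness properties and are a standard setting for minimising curvature energies, see e.g.\ \cite{Man96,Mon14}. The second approach regards the graph of the Gauss map, or the unit normal bundle, as a current without boundary. It leads to the generalised Gauss graphs of Anzellotti--Serapioni--Tamanini \cite{AST90} and to Legendrian cycles \cite{Fu98,RZ15}. It is this second structure which yields the Gauss--Bonnet theorem and the other integral formulae of submanifold geometry.

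The passage from Gauss graphs to varifolds was studied by Delladio \cite{Del96}. The opposite direction has an evident difficulty. Hutchinson's definition provides a single integration by parts, linear in the curvature, whereas a cycle satisfies an identity for the minors of the curvature of every order up to the dimension $m$. To our knowledge it has remained open whether the first property forces the second under the natural assumption $A\in L^m$, which makes these minors integrable. We show that it does.

Throughout, $2\le m<d$ and $U\subset\R^d$ is open. We identify the Grassmannian $G$ of $m$-planes with the set of orthogonal projections of rank $m$. An integral $m$-varifold $V$ in $U$ has weight $\mu=\theta\,\Hs^m\res M$, tangent planes $T_x$ and tangent projections $P(x)\in G$. It is a \emph{curvature varifold} if there are symmetric matrices $\nabla_vP\in L^1_\loc(\mu)$, linear in $v\in\R^d$, such that
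\begin{equation}\label{eq:def}
\int\Big(D_x\phi\,[Pv]+D_P\phi\,[\nabla_vP]+\phi\,H\cdot v\Big)(x,P(x))\,d\mu(x)=0
\end{equation}
for all $v\in\R^d$ and $\phi\in C^1_c(U\times\R^{d\times d})$. Here $H_i=\sum_j\nabla_jP_{ij}$.

We use the following consequence of Menne's second order rectifiability theorem and of \cite[Theorem 5.4]{Man96}. It is recorded in the remark after the main theorem of \cite{Men13}.
\begin{quote}
(R) There are countably many $m$-dimensional $C^2$ submanifolds $M_i$ covering $\mu$-almost all of $U$. At $\mu$-a.e.\ point of $M_i$, the matrix $P$ is the tangent projection of $M_i$, and $\nabla_vP$ is the derivative of that projection in the direction $Pv$.
\end{quote}
In particular $A(e,f)=(\nabla_eP)f$ is a symmetric form on $T_x$ with values in $T_x^\perp$ and trace $H$, and $|\nabla P|^2=2|A|^2$. For $v\in T_x^\perp$ we define $A^v:T_x\to T_x$ by $A^ve\cdot f=A(e,f)\cdot v$.

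If $A\in L^p$ with $p>m$, Hutchinson \cite{Hut86b} proved that $V$ is locally a sum of multivalued $C^{1,\alpha}$ graphs. At the scale-invariant exponent $p=m$ this fails even for one sheet, since a $W^{2,m}$ function need not be $C^1$, see Toro \cite{Tor94}. For a single $W^{2,m}$ graph the cycle property follows by smooth approximation. Santilli--Valentini \cite{SV24} showed that the cycle is then carried by the proximal normal bundle, and Valentini \cite{Val26} treats sets built from finitely many such graphs. The sheets of a varifold, however, may cross, touch and branch. No approximation theorem is available in this generality (see \cite{AGP98} for the approximation problem), and there is no a priori bound for the number of sheets near a point.

\subsection{The normal cycle of a curvature varifold}

Let $E=\Lambda_m\R^d$ and let $\tilde G\subset E$ be the set of unit simple $m$-vectors, which is the oriented double cover of $G$. Define
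\[
\Omega(v)=(\nabla_vP)P-P(\nabla_vP)\in\mathfrak{so}(d).
\]
This is Kato's connection form \cite{Kat50}. It appears with the opposite sign in Rivi\`ere's work on harmonic maps \cite{Riv07}, and the fact that $P$ is parallel, $\nabla P=[\Omega,P]$, is one of the structure equations of Appolloni--Sharp \cite[Section 2]{AS25}. For $e,f\in T_x$ and $v\in T_x^\perp$ we have $\Omega(e)f=A(e,f)$ and $\Omega(e)v=-A^ve$. If $\tau\in\tilde G$ is either orientation of $T_x$, its derivative along $e$ is $\Omega(e)\tau$, where $\mathfrak{so}(d)$ acts on $E$ by derivations.

Suppose that $A\in L^m_\loc(\mu)$. The \emph{Gauss graph} of $V$ is the $m$-current in $U\times E$ given by
\begin{equation}\label{eq:T}
T_V(\beta)=\int\sum_{\tau}\beta_{(x,\tau)}\big((e_1,\Omega(e_1)\tau),\dots,(e_m,\Omega(e_m)\tau)\big)\,d\mu(x).
\end{equation}
The sum is over the two orientations $\tau=e_1\wedge\dots\wedge e_m$ of $T_x$, with $(e_i)$ orthonormal. Writing $\Sp_x$ for the unit sphere of $T_x^\perp$, the \emph{normal current} of $V$ is
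\begin{equation}\label{eq:N}
N_V(\beta)=\int\!\!\int_{\Sp_x}\beta_{(x,u)}\big((e_i,-A^ue_i)_{i\le m},\,(0,n_j)_{j<d-m}\big)\,du\,d\mu(x).
\end{equation}
Here $(u,e_1,\dots,e_m,n_1,\dots,n_{d-m-1})$ is a positive orthonormal basis of $\R^d$ with $e_i\in T_x$. In codimension one, $du$ is counting measure.

Both currents have locally finite mass. By (R) and the area formula they are integer rectifiable, being carried by Borel subsets of the Gauss graphs and unit normal bundles of the $M_i$. Also $N_V\res(u\cdot dx)=0$, which is the Legendrian condition.

\begin{theorem}\label{thm:cycle}
Let $V$ be an integral curvature $m$-varifold in $U$ with $A\in L^m_\loc(\mu)$. Then $\partial T_V=0$ in $U\times E$ and $\partial N_V=0$ in $U\times\R^d$. In particular $N_V$ is a Legendrian cycle.
\end{theorem}

\begin{remark}\label{rmk:sharp}
The exponent is optimal for every $m$. Consider a convex body in $\R^{m+1}$ whose boundary is smooth except at the origin, near which it is a circular cone. Cutting off the vertex at scale $r$ produces an error $O(r^{m-1})$ in \eqref{eq:def}, so the boundary is a curvature varifold. Since $|A|\le C/|x|$, we have $A\in L^p$ for all $p<m$, and even $A\in L^{m,\infty}$. The current $N_V$ has finite mass, but its boundary consists of two disjoint $(m-1)$-spheres in $\{0\}\times\Sp^m$.
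\end{remark}

\paragraph{Outline of the Proof of Theorem \ref{thm:cycle}}
Suppose first that $\mu(B_r)\le\Lambda r^m$ for all balls. We argue by induction on the degree $k$ of the test form in the variable $\tau$. The case $k=0$ is \eqref{eq:def}. The inductive hypothesis lets us make two changes to a test form at no cost.

First, we may subtract a closed form in $\tau$. On each ball $P$ is close to boundedly many planes, so we can make the test form small along all sheets at once. This shows that the next component of $\partial T_V$ is absolutely continuous with respect to $\mu$. Second, we may replace $d\tau$ by its covariant version $d\tau-\Omega(a)\tau$, with the connection frozen at a Lebesgue point $a$. This shows that the density of that component is zero. The scheme of identifying a distributional Jacobian by blow-up is that of M\"uller \cite{Mul90}.

In general the area bound holds locally outside a closed set $Z$ of points of infinite density. We show that $Z$ has zero $m$-capacity and is therefore removable. That $Z$ is empty is proved only afterwards, as a consequence of the theorem.

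\subsection{Area bounds and the Gauss--Bonnet theorem}

Let $\omega_m$ be the volume of the unit $m$-ball and put $\Theta(a,r)=\mu(B_r(a))/(\omega_mr^m)$. If $H\in L^p$ with $p>m$, these ratios are controlled by Allard's monotonicity formula \cite{All72}. For $m=2$ the critical assumption $H\in L^2$ is enough, by work of Simon \cite{Sim93} and Kuwert--Sch\"atzle \cite{KS04}, and this gives the Li--Yau inequality \cite{LY82}. For $m\ge3$ the same computation leaves the error $\int|H|^2|x-a|^{2-m}d\mu$, which is not controlled by the $L^m$ norm. Martino--Rivi\`ere \cite[Proposition 3.7]{MR25} bound the area ratios of weak immersions of even dimension whose second fundamental form lies in the smaller space $W^{m/2-1,2}$. The cycle property gives a bound in terms of $L^m$ alone.

\begin{theorem}\label{thm:area}
Let $V$ be as in Theorem \ref{thm:cycle}.
\begin{enumerate}
\item There is $C=C(m,d)$ such that, whenever $B_R(a)\subset U$ and $0<r<R$,
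\begin{equation}\label{eq:area}
\Theta(a,r)\le C\Big(\Theta(a,R)+\int_{B_R(a)}|A|^m\,d\mu\Big).
\end{equation}
In particular, if $U=\R^d$ and $V$ has compact support, then $\mu(B_r(a))\le Cr^m\int|A|^md\mu$ for every ball.
\item The density $\Theta(a)=\lim_{r\to0}\Theta(a,r)$ exists at every $a\in U$. It is upper semicontinuous, and it is a positive integer at every point of $\spt\mu$. Every tangent varifold at $a$ is a sum of $\Theta(a)$ planes through the origin, not necessarily distinct.
\end{enumerate}
\end{theorem}

Let $\sigma_k$ be the $k$-th elementary symmetric function of the eigenvalues, and define the Lipschitz--Killing densities
\[
\ee_k(x)=\frac1{|\Sp^{d-1}|}\int_{\Sp_x}\sigma_k(-A^u)\,du,\qquad 0\le k\le m.
\]
Then $\ee_m$ is the Chern--Gauss--Bonnet integrand, whose integral over a closed smooth submanifold is the Euler characteristic. It equals $K/2\pi$ when $m=2$, and it vanishes when $m$ is odd.

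\begin{theorem}\label{thm:GB}
\begin{enumerate}
\item If $V$ is a compactly supported integral curvature $m$-varifold in $\R^d$ with $A\in L^m(\mu)$, then
\[
\chi(V):=\int\ee_m\,d\mu\in\Z.
\]
\item Let $V_j$ be integral curvature $m$-varifolds in $U$ converging to $V$, and suppose that the measures $(1+|A_j|^m)\mu_j$ are locally uniformly bounded. Along a subsequence there are a locally finite set $S\subset U$ and integers $n_a$ such that, as Radon measures,
\[
\ee_k(V_j)\,\mu_j\to\ee_k(V)\,\mu\quad(k<m),\qquad
\ee_m(V_j)\,\mu_j\to\ee_m(V)\,\mu+\sum_{a\in S}n_a\delta_a .
\]
If the $A_j$ are locally bounded in $L^p(\mu_j)$ for some $p>m$, then all $n_a$ vanish.
\end{enumerate}
\end{theorem}

In part 2 the limit $V$ is an integral curvature varifold with $A\in L^m_\loc(\mu)$, by Hutchinson's compactness and lower semicontinuity theorem \cite[5.3.2]{Hut86a}.

\begin{remark}
In the example of Remark \ref{rmk:sharp} the density at the vertex lies in $(0,1)$, and for even $m$ we have $1<\int\ee_m\,d\mu<2$. So the exponent is also optimal in the integrality statements above.
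\end{remark}

\begin{remark}
Theorem \ref{thm:GB} makes a topological constraint available in the varifold setting. Let $p>m$, and consider the integral curvature varifolds in $\R^d$ with $A\in L^p$, support in a given compact set, given mass and given $\chi$. If this class is not empty, then by Theorem \ref{thm:GB} and \cite[5.3.2]{Hut86a} it contains a minimiser of $\int|A|^pd\mu$.
\end{remark}

Our argument does not give a sharp constant in Theorem \ref{thm:area}.

\begin{question}
For $m\ge3$, what is the least $C$ such that $\Theta(a)\le C\int|A|^md\mu$ for all compactly supported integral curvature varifolds?
\end{question}

\section{Proof of Theorem \ref{thm:cycle}}

Balls are open, and $C$ depends only on $m$ and $d$ unless stated otherwise. Applying \eqref{eq:def} to the components of a vector field $X\in C^1_c(U\times G,\R^d)$ gives
\begin{equation}\label{eq:div}
\int(\Div_VX+H\cdot X)\,d\mu=0,\qquad
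\Div_VX=\sum_{i=1}^m e_i\cdot\big(D_xX[e_i]+D_PX[\nabla_{e_i}P]\big).
\end{equation}
Following Hutchinson \cite{Hut86b}, we take $X=\phi(P)\gamma(|y-x|)(y-x)$, where $\phi$ is $C^1$ and $0\le\phi\le1$. The usual derivation of the monotonicity formula \cite[\S17]{Sim83} then gives
\begin{equation}\label{eq:mono}
t^{-m}\!\int_{B_t(x)}\!\phi(P)\,d\mu\le r^{-m}\!\int_{B_r(x)}\!\phi(P)\,d\mu
+C(1+\|D\phi\|_\infty)\int_t^r\! s^{-m}\!\int_{B_s(x)}\!|A|\,d\mu\,ds
\end{equation}
whenever $0<t<r$ and $B_r(x)\Subset U$.

Our first lemma is a pointwise variant of the Poincar\'e inequalities with several medians of Hutchinson \cite{Hut90} and Menne \cite{Men16}.

\begin{lemma}\label{lem:planes}
Let $V$ be an integral curvature varifold in $U$, let $B_{R+r}(a)\Subset U$, and put
\[
g(x)=\int_0^rs^{-m}\int_{B_s(x)}|A|\,d\mu\,ds .
\]
There is a non-empty set $Y\subset G$ with $\#Y\le1+2\mu(B_{R+r}(a))/(\omega_mr^m)$ such that $\dist(P(x),Y)\le Cg(x)$ for $\mu$-a.e.\ $x\in B_R(a)$.
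\end{lemma}

\begin{proof}
Let $F$ be the set of Lebesgue points of $P$ in $B_R(a)$ at which the density exists and lies in $[1,\infty)$. It has full measure in $B_R(a)$. Given $x\in F$ and $0<\ell\le\diam G$, choose $\phi$ supported in the ball of radius $\ell$ about $P(x)$, with $\phi(P(x))=1$ and $\|D\phi\|_\infty\le2/\ell$. Letting $t\to0$ in \eqref{eq:mono} gives
\[
\omega_m\le r^{-m}\mu\big(B_r(x)\cap\{|P-P(x)|<\ell\}\big)+C_1g(x)/\ell .
\]
Fix $\delta>0$ and put $\ell(x)=2C_1g(x)/\omega_m+\delta$. For $x\in F_1:=F\cap\{\ell\le\diam G\}$ we obtain
\begin{equation}\label{eq:heavy}
\mu\big(B_{R+r}(a)\cap\{|P-P(x)|<\ell(x)\}\big)\ge\tfrac12\omega_mr^m .
\end{equation}
As long as $F_i\ne\emptyset$, pick $x_i\in F_i$ with $\ell(x_i)\le2\inf_{F_i}\ell$ and set
\[
F_{i+1}=\{x\in F_i:\ |P(x)-P(x_i)|\ge\ell(x)+\ell(x_i)\}.
\]
The sets in \eqref{eq:heavy} belonging to the points $x_i$ are disjoint. Hence the process stops after at most $2\mu(B_{R+r}(a))/(\omega_mr^m)$ steps. Every $x\in F_1$ is discarded at some step $i$, and then $|P(x)-P(x_i)|<3\ell(x)$.

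Let $Y_\delta$ consist of the planes $P(x_i)$ and one arbitrary plane. Then $\dist(P,Y_\delta)\le3\ell$ on $F$, the bound being trivial on $F\setminus F_1$. We take for $Y$ a subsequential limit of $Y_\delta$ as $\delta\to0$.
\end{proof}

The next lemma is essentially contained in \cite{Hut86b}. We include the short proof.

\begin{lemma}\label{lem:flat}
Let $V_j$ be integral curvature varifolds in a ball, or in balls exhausting $\R^d$. Suppose that their masses are locally bounded and that $\int_K|A_j|\,d\mu_j\to0$ for all compact $K$. Then a subsequence converges to a locally finite sum of affine $m$-planes with integer multiplicities.
\end{lemma}

\begin{proof}
By Allard's compactness theorem \cite[6.4]{All72} a subsequence converges to an integral varifold $V$. It satisfies \eqref{eq:def} with $\nabla P=0$. By Lemma \ref{lem:planes}, $P$ takes only finitely many values $P_i$ on any relatively compact ball $B$.

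Choosing $\phi$ in \eqref{eq:def} to isolate $P_i$, we find that $\mu_i=\mu\res\{P=P_i\}$ satisfies $\partial_v\mu_i=0$ in $B$ for all $v\in P_i\R^d$. As $B$ is convex, $\mu_i$ coincides in $B$ with the product of Lebesgue measure on $P_i\R^d$ and a measure $\sigma$ on its orthogonal complement. The density of $\mu_i$ at $x$ is $\sigma(\{x-P_ix\})$, and this is a positive integer for $\mu_i$-a.e.\ $x$. So $\sigma$ is a sum of atoms of integer weight.
\end{proof}

\begin{lemma}\label{lem:iterate}
For each integer $Q\ge0$ there are $\eps,\lambda\in(0,1)$, depending on $Q,m,d$, with the following property. If $V$ is an integral curvature varifold in $B_r(a)$ with $\Theta(a,r)\le Q+\frac12$ and $\int_{B_r(a)}|A|^md\mu\le\eps$, then
\[
\Theta(a,\lambda^ir)\le Q+\tfrac12\qquad\text{for all }i\ge0 .
\]
\end{lemma}

\begin{proof}
By scaling and iteration it suffices to treat $i=1$, $a=0$ and $r=1$. Choose $\lambda$ with $(Q+1)(1-\lambda^2)^{m/2}>Q+\frac12$. If no $\eps$ works, H\"older's inequality and Lemma \ref{lem:flat} give a sum of planes whose weight satisfies
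\[
\mu(B_1)\le(Q+\tfrac12)\omega_m,\qquad \mu(\overline{B_\lambda})\ge(Q+\tfrac12)\omega_m\lambda^m .
\]
A plane meeting $\overline{B_\lambda}$ has area at least $(1-\lambda^2)^{m/2}\omega_m$ in $B_1$. So there are at most $Q$ such planes, counted with multiplicity, and $\mu(\overline{B_\lambda})\le Q\omega_m\lambda^m$. This is a contradiction.
\end{proof}

Since $\eps$ depends on $Q$, this lemma does not exclude points of infinite density. We first prove the theorem when the area ratios are bounded.

\begin{proposition}\label{prop:bounded}
Let $V$ be as in Theorem \ref{thm:cycle}, and suppose that $\mu(B_r(x))\le\Lambda r^m$ for all balls contained in $U$. Then $\partial T_V=0$.
\end{proposition}

\begin{proof}
Write $T=T_V$. Its support lies in $U\times\tilde G$, so test forms need only have compact support in $x$. A form on $U\times E$ has \emph{vertical degree} $k$ if each of its terms contains exactly $k$ of the differentials of the coordinates of $\tau\in E$. We show by induction on $k=0,\dots,m-1$ that $\partial T$ vanishes on $(m-1)$-forms of vertical degree $k$.

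\smallskip
\emph{Step 1: the case $k=0$.} Let $\beta=\phi(x,\tau)\,dx^I$ with $|I|=m-1$. For $\tau\in\tilde G$ define a vector $X(\tau)$ in the plane of $\tau$ by $v\cdot X(\tau)=\langle v^\flat\wedge dx^I,\tau\rangle$. Summing over the two orientations of $P$ gives a smooth field
\[
W(x,P)=\sum_\tau\phi(x,\tau)X(\tau)
\]
on $U\times G$. It is tangential, so $H\cdot W=0$.

On an oriented piece of $M_i$, the contraction of $X$ with the volume form is the closed form $dx^I$. Hence $X$ is divergence free there. By (R), $\Div_VW$ is therefore equal $\mu$-a.e.\ to the integrand of $T(d\beta)$ in \eqref{eq:T}. Now \eqref{eq:div} gives $T(d\beta)=0$.

\smallskip
\emph{Step 2: subtracting a closed form.} Let $1\le k\le m-1$ and assume the claim for smaller vertical degrees. Fix a smooth compactly supported $k$-form $\alpha$ on $E$ and a multi-index $I$ with $|I|=m-1-k$. By density of products, it suffices to show that the distribution
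\[
L(\psi)=\partial T(\psi\,\alpha\wedge dx^I),\qquad\psi\in C_c^\infty(U),
\]
vanishes. For the rest of the proof, constants may depend on $\Lambda$ and $\alpha$.

For any smooth $(k-1)$-form $\gamma$ on $E$,
\begin{equation}\label{eq:exact}
\partial T(\psi\,d\gamma\wedge dx^I)=\partial T\big(d(\psi\,\gamma\wedge dx^I)\big)-\partial T(d\psi\wedge\gamma\wedge dx^I)=0 .
\end{equation}
The first term vanishes because $\partial\partial T=0$, and the second has vertical degree $k-1$.

Let $B=B_r(a)$ with $3B\subset U$, and apply Lemma \ref{lem:planes} with $R=r$. It gives a set $Y$ with $\#Y\le C$. We can write $g(x)=\int\kappa(x,y)|A(y)|\,d\mu(y)$, where $\kappa(x,y)=\int_0^rs^{-m}1_{\{|x-y|<s\}}\,ds$. For $x\in B$ and $y\in2B$, the $\mu$-integral of $\kappa$ in either variable is at most $\Lambda r$. By Schur's test, the function $g_B=r^{-1}\dist(P,Y)$ satisfies
\begin{equation}\label{eq:poinc}
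\int_Bg_B^m\,d\mu\le C\int_{2B}|A|^m\,d\mu .
\end{equation}

Let $\tilde Y\subset\tilde G$ consist of both orientations of the planes in $Y$. Lemma \ref{lem:forms} in the appendix gives a form $\alpha'=\alpha-d\gamma$ that vanishes on $\tilde Y$ and has $\|D\alpha'\|_\infty\le C$. Since $\tilde G\to G$ is a smooth covering of compact manifolds, both orientations $\tau$ of $T_x$ satisfy
\begin{equation}\label{eq:small}
|\alpha'(\tau)|\le C\,r\,g_B(x).
\end{equation}
By \eqref{eq:exact}, we may use $\alpha'$ in place of $\alpha$ to compute $L$.

\smallskip
\emph{Step 3: $L$ is absolutely continuous.} Put $\nu=(1+|A|^m)\mu$. For $\psi\in C_c^\infty(B)$ we have
\[
L(\psi)=T(d\psi\wedge\alpha'\wedge dx^I)+T(\psi\,d\alpha'\wedge dx^I).
\]
Each vertical differential contributes at most $C|A|$ in \eqref{eq:T}. Using \eqref{eq:small}, \eqref{eq:poinc} and $k+1\le m$, we get
\[
|L(\psi)|\le C\big(\|\psi\|_\infty+r\|D\psi\|_\infty\big)\int_B\big(g_B|A|^k+|A|^{k+1}\big)d\mu
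\le C\big(\|\psi\|_\infty+r\|D\psi\|_\infty\big)\nu(2B).
\]
Now let $\psi\in C_c^\infty(U)$ be arbitrary and let $r$ be small. Take a partition of unity on $\spt\psi$, with gradients at most $C/r$, subordinate to balls $B_j$ of radius $r$ whose doubles have bounded overlap. Then
\[
|L(\psi)|\le C\sum_j\Big(\sup_{B_j}|\psi|+r\|D\psi\|_\infty\Big)\nu(2B_j).
\]
Letting $r\to0$ gives $|L(\psi)|\le C\int|\psi|\,d\nu$. Hence $L=f\mu$ for some $f\in L^1_\loc(\mu)$.

\smallskip
\emph{Step 4: $f=0$.} Let $a$ be a Lebesgue point of $f$ and an $L^m$ Lebesgue point of $\Omega$ with respect to $\mu$, at which $\mu$ has positive finite density. Almost every point has these properties. Constants may now depend on $a$. Consider the $E$-valued one-form
\[
\vartheta=d\tau-\Omega_a(dx)\,\tau
\]
on $U\times E$, where $\Omega_a$ is the value of $\Omega$ at $a$. On a vector $(e,\Omega_x(e)\tau)$ appearing in \eqref{eq:T}, it takes the value $(\Omega_x-\Omega_a)(e)\tau$. So each component of $\vartheta$ contributes at most $Cw$ in \eqref{eq:T}, where $w(x)=|\Omega_x-\Omega_a|$. Each component of $d\vartheta=\Omega_a(dx)\wedge d\tau$ contributes at most $C|A|$.

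With $B=B_r(a)$ and $\alpha'$ as in Step 2, write $\alpha'=\sum_Jc_J(\tau)\,d\tau^J$ and set $\tilde\alpha=\sum_Jc_J(\tau)\,\vartheta^J$. The difference $\tilde\alpha-\alpha'$ is a sum of terms of vertical degree less than $k$. By the inductive hypothesis,
\[
L(\psi)=T\big(d(\psi\,\tilde\alpha\wedge dx^I)\big).
\]
Take $\psi(x)=\zeta((x-a)/r)$, where $\zeta\in C_c^\infty(B_1)$ is non-negative and equals $1$ on $B_{1/2}$. The exterior derivative falls on $\psi$, on $c_J$ or on a factor of $\vartheta^J$. By \eqref{eq:small} these three cases give
\[
|L(\psi)|\le C\int_B\Big(g_B\,w^k+|A|\,w^k+r\,g_B\,|A|\,w^{k-1}\Big)d\mu .
\]
By the choice of $a$ and \eqref{eq:poinc}, as $r\to0$,
\[
\int_B\big(1+g_B^m+|A|^m\big)d\mu=O(r^m),\qquad\int_Bw^m\,d\mu=o(r^m).
\]
Since $1\le k\le m-1$, H\"older's inequality yields $L(\psi)=o(r^m)$. On the other hand $L(\psi)=(f(a)+o(1))\int\psi\,d\mu$ and $\int\psi\,d\mu\ge cr^m$. Thus $f(a)=0$, and the induction is complete.
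\end{proof}

Now let $V$ be as in Theorem \ref{thm:cycle} and set
\[
Z=\{a\in U:\ \Theta(a,r)\to\infty\text{ as }r\to0\}.
\]
Then $\mu(Z)=0$, because $V$ is rectifiable. If $a\notin Z$, there is an integer $Q$ such that $\Theta(a,r)<Q$ for arbitrarily small $r$. Choose such an $r$ for which $\int_{B_r(a)}|A|^md\mu$ is less than the $\eps$ of Lemma \ref{lem:iterate}. That lemma then applies, with a slightly smaller radius, at all centres near $a$. So $a$ has a neighbourhood in which the hypothesis of Proposition \ref{prop:bounded} holds. It follows that $Z$ is relatively closed and that
\begin{equation}\label{eq:offZ}
\partial T_V=0\quad\text{in }(U\setminus Z)\times E .
\end{equation}

\begin{lemma}\label{lem:cap}
Suppose that $\mu(U)+\int_U|A|^md\mu<\infty$. There is a function $\varrho\in L^m(\mu)$ with the following property. If $K\subset Z$ is compact and $W\subset U$ is an open set containing $K$, then there is $\psi\in C_c^\infty(W)$ with $0\le\psi\le1$, $\psi=1$ near $K$, and $|D\psi|\le1+\varrho$.
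\end{lemma}

\begin{proof}
Regard $\mu$ as a finite measure on $\R^d$. With the convention $0/0=0$, put
\[
h_x(s)=\frac1{\mu(B_{3s}(x))}\int_{B_s(x)}|A|\,d\mu,\qquad
\varrho(y)=\sup\{h_x(s):\ y\in B_s(x)\}.
\]
Because of the factor $3$, the Vitali covering lemma shows that this maximal operator is of weak type $(1,1)$ with respect to $\mu$. It is bounded on $L^\infty$, so $\varrho\in L^m(\mu)$ by interpolation.

We claim that $\int_0^rh_x(s)\,ds=\infty$ for all $x\in Z$ and $r>0$. For small $r$, \eqref{eq:mono} with $\phi=1$ gives
\[
\Theta(x,t)\le\Theta(x,r)+C_2\int_t^r\Theta(x,3s)\,h_x(s)\,ds,\qquad0<t<r .
\]
If the claim fails, we can choose $r$ with $C_2\int_0^rh_x\le\frac12$. Then for all $t\in(0,r)$,
\[
\sup_{[t,3r]}\Theta(x,\cdot)\le\sup_{[r,3r]}\Theta(x,\cdot)+\tfrac12\sup_{[t,3r]}\Theta(x,\cdot).
\]
So $\Theta(x,\cdot)$ is bounded near $0$, which contradicts $x\in Z$.

For $x\in K$ put $\bar h_x(t)=t^{-1}\int_t^{2t}h_x(s)\,ds$. This function is continuous on $(0,\infty)$ and satisfies $\bar h_x(|y-x|)\le\varrho(y)$. By the claim and Fubini's theorem it is not integrable at $0$. Choose $r_x$ with $B_{r_x}(x)\Subset W$, and a continuous function $q_x$, compactly supported in $(0,r_x)$, with $0\le q_x\le\bar h_x$ and $\int q_x=1$. Then
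\[
\psi_x(y)=\int_{|y-x|}^\infty q_x(t)\,dt
\]
equals $1$ near $x$ and is compactly supported in $W$.

By compactness, the maximum of finitely many $\psi_{x_i}$ equals $1$ near $K$. It is Lipschitz, and its gradient is bounded Lebesgue-a.e.\ by $q(y)=\max_iq_{x_i}(|y-x_i|)$. The function $q$ is uniformly continuous and $q\le\varrho$. A sufficiently fine mollification of this maximum is the required $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cycle}]
The statement is local, so we may assume that $\mu(U)+\int_U|A|^md\mu<\infty$. Let $\beta$ be a compactly supported $(m-1)$-form on $U\times E$. Let $K$ be the intersection of $Z$ with the projection of $\spt\beta$ to $U$, and take $W$ and $\psi$ as in Lemma \ref{lem:cap}. By \eqref{eq:offZ} we have $\partial T_V((1-\psi)\beta)=0$. Therefore
\[
|\partial T_V(\beta)|=|T_V(d\psi\wedge\beta+\psi\,d\beta)|
\le C_\beta\int_W\Big((1+\varrho)(1+|A|)^{m-1}+(1+|A|)^m\Big)d\mu .
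\]
The integrand belongs to $L^1(\mu)$ and does not depend on $W$. Since $\mu(K)=0$, letting $W$ decrease to $K$ gives $\partial T_V=0$.

To pass to normal bundles, consider the vector bundle $\{(x,\tau,v):v\perp\tau\}$ over $U\times\tilde G$. Orient it so that $\tau$ followed by the fibre is positive. For a compactly supported form $\beta$ on $U\times\R^d$, let $\mathcal I\beta$ be the integral over the fibres of its pull-back under $(x,\tau,v)\mapsto(x,v)$. Then $d\mathcal I=\pm\mathcal Id$, see \cite[\S6]{BT82}. The current $T_V$ only sees restrictions of forms to $U\times\tilde G$, so $\hat N_V(\beta)=\frac12T_V(\mathcal I\beta)$ defines a $d$-current with $\partial\hat N_V=0$.

The vector $(e,\Omega(e)\tau)$ lifts to $(e,\Omega(e)\tau,\Omega(e)v)$, and $\Omega(e)v=-A^ve$. Hence
\begin{equation}\label{eq:Nhat}
\hat N_V(\beta)=\int\!\!\int_{T_x^\perp}\beta_{(x,v)}\big((e_i,-A^ve_i)_{i\le m},\,(0,n_j)_{j\le d-m}\big)\,dv\,d\mu(x),
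\end{equation}
where $(e_1,\dots,e_m,n_1,\dots,n_{d-m})$ is a positive orthonormal basis with $e_i\in T_x$. The same construction for the unit sphere bundle gives $\pm N_V$. Thus $\partial N_V=0$.
\end{proof}

\section{Proof of Theorems \ref{thm:area} and \ref{thm:GB}}

The area bound comes from the homotopy invariance of the degree of a perturbed Gauss map on the normal bundle. The unperturbed map is the one used by Chern--Lashof \cite{CL57}.

\begin{proof}[Proof of Theorem \ref{thm:area}]
\emph{Part 1.} We may assume that $a=0$ and that the right-hand side of \eqref{eq:area} is finite. Fix $\eta\in C_c^\infty(B_{1/2})$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/3}$. For a smooth map $F:\R^d\to\overline{B_1}$ put $\Phi_F(x,v)=F(x)+v$. On the frame in \eqref{eq:Nhat}, the form $\Phi_F^*(\eta\,dy^1\wedge\dots\wedge dy^d)$ takes the value
\[
J_F(x,v)=\eta(F(x)+v)\,\det\big(P\,DF(x)|_{T_x}-A^v\big).
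\]
Note that $J_F=0$ unless $|v|<3/2$.

Suppose that $F=F_0$ outside $B_{R/2}$. The homotopy formula along $F_0+t(F-F_0)$ shows that the two pulled-back forms differ by the differential of a form supported in $\overline{B_{R/2}}\times\overline{B_{3/2}}$. Since $\partial\hat N_V=0$,
\begin{equation}\label{eq:degree}
\int_{B_R}\int_{T_x^\perp}J_F\,dv\,d\mu=\int_{B_R}\int_{T_x^\perp}J_{F_0}\,dv\,d\mu .
\end{equation}
We choose
\[
F(x)=\frac{x}{\rho(x)},\qquad\rho(x)=(16r^2+|x|^2)^{1/2},\qquad F_0=\xi F .
\]
Here $0\le\xi\le1$, $\xi=0$ on $B_{R/4}$, $\xi=1$ outside $B_{R/2}$, and $|D\xi|\le C/R$. We have $DF=\rho^{-1}(\mathrm{Id}-F\otimes F)$, so $|DF_0|\le C/R$. The right-hand side of \eqref{eq:degree} is therefore at most $C\int_{B_R}(R^{-m}+|A|^m)\,d\mu$.

Where $\eta(F+v)\ne0$ we have $|PF|=|P(F+v)|<\frac12$. At such points the symmetric map
\[
P\,DF|_{T_x}=\rho^{-1}(\mathrm{Id}-PF\otimes PF)
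\]
has its eigenvalues in $[\frac3{4\rho},\frac1\rho]$. If $|A|\le\frac1{6\rho}$, then $\|A^v\|\le\frac1{4\rho}$ and the determinant in $J_F$ is at least $(2\rho)^{-m}$. Otherwise both $\rho^{-m}$ and the absolute value of the determinant are at most $C|A|^m$. In either case
\[
J_F\ge\eta(F+v)\big((2\rho)^{-m}-C|A|^m\big).
\]
For $x\in B_r$ we have $|F|\le\frac14$ and $\rho\le5r$, and $\eta(F+v)=1$ when $|v|<\frac1{12}$. So the left-hand side of \eqref{eq:degree} is at least
\[
c\,r^{-m}\mu(B_r)-C\int_{B_R}|A|^m\,d\mu .
\]
This proves \eqref{eq:area}. For compactly supported $V$, let $R\to\infty$.

\smallskip
\emph{Part 2.} Fix $a\in U$. By part 1, $\Theta(a,r)$ is bounded for small $r$. Let $q$ be its lower limit as $r\to0$. Since $\int_{B_r(a)}|A|^md\mu\to0$, Lemma \ref{lem:flat} shows that every sequence of rescalings of $V$ about $a$, by radii $r_j\to0$, has a subsequence converging to a sum of affine planes.

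The limit has bounded area ratios $\Theta_\infty(s)=\lim_j\Theta(a,sr_j)$ about the origin. So it consists of finitely many planes, say $n$, of which $n_0$ pass through the origin. The function $\Theta_\infty$ is continuous and non-decreasing, with limits $n_0$ at $0$ and $n$ at $\infty$. Since $\Theta_\infty\ge q$, we always have $n_0\ge q$. If the $r_j$ are chosen with $\Theta(a,r_j)\to q$, then $q=\Theta_\infty(1)\ge n_0$. Hence $q$ is an integer.

Lemma \ref{lem:iterate} with $Q=q$ now gives $r>0$ such that $\Theta(a,\lambda^ir)\le q+\frac12$ for all $i$. For any limit as above and any $s>0$, it follows that $\Theta_\infty\le q+\frac12$ at some point of $[s,s/\lambda]$. Thus $n\le q$, and so $n=n_0=q$. Every limit is therefore a sum of $q$ planes through the origin, and $\Theta(a,r)\to q$.

Applying Lemma \ref{lem:iterate} at centres near $a$ shows that the density is at most $q$ in a neighbourhood of $a$. This is upper semicontinuity. If $q=0$, then $\mu$ vanishes near $a$, because the density is at least $1$ at $\mu$-a.e.\ point.
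\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GB}]
Consider the $(d-1)$-form on $\R^d\times\Sp^{d-1}$ whose value at $(x,u)$ on the vectors $(y_i,z_i)$ is
\[
\det(u,\,ty_1+z_1,\dots,ty_{d-1}+z_{d-1}).
\]
Let $\kappa_k$ be the coefficient of $t^{m-k}$ in this form. On the frame in \eqref{eq:N} the form equals $\det(t-A^u)$. Hence
\begin{equation}\label{eq:LK}
N_V(\psi\,\kappa_k)=|\Sp^{d-1}|\int\psi\,\ee_k\,d\mu,\qquad\psi\in C_c(U).
\end{equation}
Each term of $\kappa_k$ contains $m-k$ of the differentials $dx^i$, and $\kappa_m$ is the volume form of $\Sp^{d-1}$.

If $\mathcal R$ is a compactly supported integer rectifiable $(d-1)$-cycle in $\R^d\times\Sp^{d-1}$, then its push-forward to $\Sp^{d-1}$ is an integer multiple of the sphere, by the constancy theorem. That is,
\begin{equation}\label{eq:int}
\mathcal R(\kappa_m)\in|\Sp^{d-1}|\,\Z .
\end{equation}
Part 1 follows by taking $\mathcal R=N_V$.

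For part 2 we decompose the limit current as in the theory of Cartesian currents \cite{GMS98}. By Theorem \ref{thm:cycle}, the $N_{V_j}$ are integer rectifiable cycles with locally bounded mass. By the Federer--Fleming compactness theorem \cite[27.3]{Sim83}, a subsequence converges to an integer rectifiable cycle $N_\infty$. For a current $N$, let $N^{(h)}$ be its restriction to forms containing exactly $h$ of the $dx^i$. For $h>m$ all these restrictions vanish.

Let $\lambda_j$ and $\lambda$ be the measures $du\,d\mu_j$ and $du\,d\mu$ on $U\times\Sp^{d-1}$. Varifold convergence gives $\lambda_j\to\lambda$. It also gives $N_\infty^{(m)}=N_V^{(m)}$, since this component does not involve the curvature. For $1\le h\le m$ and $\beta$ supported in a compact set $K$, H\"older's inequality gives
\[
|N_{V_j}^{(h)}(\beta)|\le C\int|\beta|\,|A_j|^{m-h}\,d\lambda_j\le C_K\Big(\int|\beta|^{m/h}\,d\lambda_j\Big)^{h/m}.
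\]
Passing to the limit, $N_\infty^{(h)}$ is absolutely continuous with respect to $\lambda$ for every $h\ge1$.

Let $\Gamma$ be a Borel rectifiable set carrying $N_V$ with non-zero multiplicity. Then $\lambda$ is concentrated on $\Gamma$. Two rectifiable sets have the same tangent plane almost everywhere on their intersection, so $N_\infty\res\Gamma=N_V\res f$ for some Borel function $f$. The component $N_V^{(m)}$ has non-zero density almost everywhere on $\Gamma$, and it equals $N_\infty^{(m)}$. Hence $f=1$. Consequently
\[
\mathcal R=N_\infty-N_V=N_\infty\res\Gamma^c
\]
satisfies $\mathcal R^{(h)}=0$ for all $h\ge1$. By \eqref{eq:LK} this proves the convergence for $k<m$.

By Theorem \ref{thm:cycle} applied to $V$, the integer rectifiable current $\mathcal R$ is a cycle. For $\psi\in C_c^\infty(U)$ we therefore have $\partial(\mathcal R\res\psi)=-\mathcal R\res d\psi=0$. By approximation in $L^1(\|\mathcal R\|)$, the current $\mathcal R\res(F\times\Sp^{d-1})$ is a cycle for every Borel set $F\Subset U$. By \eqref{eq:int}, the signed Radon measure
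\[
n(F)=|\Sp^{d-1}|^{-1}\big(\mathcal R\res(F\times\Sp^{d-1})\big)(\kappa_m)
\]
takes only integer values. It is thus a locally finite sum of integer point masses. By \eqref{eq:LK}, $\ee_m(V_j)\mu_j\to\ee_m(V)\mu+n$.

Finally, suppose that the $A_j$ are locally bounded in $L^p$ with $p>m$. Then H\"older's inequality gives
\[
\limsup_j\int_{B_r(a)}|A_j|^m\,d\mu_j\le C\mu\big(\overline{B_r(a)}\big)^{1-m/p},
\]
which tends to $0$ as $r\to0$. So $n$ has no atoms, and $n=0$.
\end{proof}

\appendix
\section{Correcting a form at finitely many points}

The constant in the following lemma does not depend on the distances between the points.

\begin{lemma}\label{lem:forms}
Let $\alpha$ be a smooth $k$-form on a Euclidean space $E$, with $k\ge1$, and let $y_1,\dots,y_n\in E$ be distinct. There is a smooth $(k-1)$-form $\gamma$ such that $\alpha'=\alpha-d\gamma$ vanishes at every $y_i$ and
\[
\|D\alpha'\|_\infty\le C^n\|D\alpha\|_\infty,\qquad C=C(\dim E).
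\]
\end{lemma}

\begin{proof}
A constant $k$-form $c$ is the differential of $\frac1k\iota_{\tau-y}c$, for any $y\in E$. So $\alpha_1=\alpha-\alpha(y_1)$ has the required properties when $n=1$.

Suppose that $\alpha_j$ vanishes at $y_1,\dots,y_j$. Let $\delta$ be the distance from $y_{j+1}$ to these points, and put $c=\alpha_j(y_{j+1})$. Then $|c|\le\delta\|D\alpha_j\|_\infty$. Fix $\zeta\in C_c^\infty(B_1)$ equal to $1$ near $0$, and set
\[
\gamma_j(\tau)=\frac1k\,\zeta\Big(\frac{\tau-y_{j+1}}\delta\Big)\,\iota_{\tau-y_{j+1}}c .
\]
The form $d\gamma_j$ equals $c$ at $y_{j+1}$ and vanishes at $y_1,\dots,y_j$. Moreover
\[
\|D(d\gamma_j)\|_\infty\le C|c|/\delta\le C\|D\alpha_j\|_\infty .
\]
Hence $\alpha_{j+1}=\alpha_j-d\gamma_j$ continues the induction.
\end{proof}

\end{document}
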